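\documentclass[11pt]{amsart}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}
\usepackage{amssymb,mathtools,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Lip}{\mathrm{Lip}}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\card}{card}
\newcommand{\exend}{\hfill $\Diamond$}

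\begin{document}

\title[Khintchine's theorem for Riesz products]
{Khintchine's theorem for Riesz products\\ and the Thue--Morse measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Khintchine's dichotomy for rational approximation is known to hold
  for self-similar measures, which are built from independent choices.
  We prove it for every measure on the unit interval whose digits in
  some integer base are non-concentrated and depend on each other
  through matrices of sub-exponential rank. This covers the
  Thue--Morse measure, Riesz products along the powers of an integer
  $b\geqslant 3$, all continuous $g$-measures with a H\"older continuous
  $g$ that may vanish, and the continuous spectrum of every primitive
  substitution of constant length. The dimension of the measure may be
  arbitrarily small.
\end{abstract}

\maketitle

\section{Introduction}

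The Thue--Morse measure is the singular continuous probability measure
\[
  \mu_{\mathrm{TM}} \, = \prod_{j\geqslant 0}
  \bigl( 1-\cos(2\pi 2^{j}x) \bigr)
\]
on $\TT=\RR/\ZZ$, which we identify with $[0,1)$; see \cite{Q} for
background. Its typical points are far from normal in base $2$. We
ask whether they can also be distinguished from Lebesgue-typical
points by the quality of their rational approximations, and we ask the
same for the other singular measures of this kind that occur in
harmonic analysis and spectral theory.

For a non-increasing function $\psi\colon\NN\to(0,\infty)$, put
\[
  W(\psi) \, = \, \bigl\{ x \in [0,1) : |qx-p|<\psi(q)
  \text{ for infinitely many } (p,q)\in\ZZ\times\NN \bigr\} .
\]
We say that a finite measure $\mu$ has the \emph{Khintchine property}
if, for every such $\psi$, the set $W(\psi)$ is $\mu$-null when
$\sum_q\psi(q)<\infty$ and has full $\mu$-measure when
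$\sum_q\psi(q)=\infty$. Khintchine's theorem says that Lebesgue
measure has this property. The problem of extending it to natural
singular measures goes back to a question of Mahler \cite{Mahler} on
the Cantor set, and was put forward by Kleinbock, Lindenstrauss and
Weiss \cite[Sec.~10.1]{KLW}. Geometric regularity alone cannot
suffice, since there are Ahlfors regular measures on the badly
approximable numbers. B\'enard, He and Zhang \cite{BHZ} solved the
problem for self-similar measures. Here, we solve it for several
classical families in which the digits are no longer independent.

Fix an integer $b\geqslant 2$, let $\Sigma=\{0,\ldots,b-1\}$, and let
$Tx=bx \bmod 1$. A word $u\in\Sigma^n$ has the value
$\bar u=\sum_{i=1}^{n}u_ib^{-i}$ and defines the cylinder
$[u]=[\bar u,\bar u+b^{-n})$. Measures without atoms are called
\emph{continuous}, and they may equally be viewed as measures on
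$\Sigma^{\NN}$. A function $g\colon\Sigma^{\NN}\to[0,1]$ with
$\sum_{a\in\Sigma}g(ay)=1$ for all $y$ is a \emph{$g$-function}. A
$T$-invariant probability measure is a \emph{$g$-measure} if the
conditional probability of the first digit being $a$, given the
sequence $y$ of later digits, is $g(ay)$; see \cite{Keane}. For
$\mu_{\mathrm{TM}}$, one has $b=2$ and $g(x)=\sin^2(\pi x)$. Finally,
write $e_r(x)=\ee^{2\pi\ii rx}$ and
$\widehat{\mu}(r)=\int e_r\dd\mu$. In line with \cite{AS}, we call
$\widehat{\mu}$ \emph{$b$-regular} if the sequences
$\bigl(\widehat{\mu}(b^kn+r)\bigr)_{n\in\ZZ}$ with $k\geqslant0$ and
$0\leqslant r<b^k$ span a space of finite dimension.

\begin{theorem}\label{thm:main}
  A continuous probability measure\/ $\mu$ on\/ $[0,1)$ has the
  Khintchine property in each of the following cases.
\begin{enumerate}\itemsep=2pt
\item It is a\/ $g$-measure for a H\"older continuous\/ $g$-function,
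  with no restriction on the zeros of\/ $g$.
\item It is a Riesz product\/
  $\prod_{j\geqslant1}\bigl(1+\operatorname{Re}(a_j\,
  \ee^{2\pi\ii b^{j-1}x})\bigr)$ with\/ $b\geqslant3$ and arbitrary
  complex coefficients\/ $|a_j|\leqslant1$.
\item The sequence\/ $\widehat{\mu}$ is\/ $b$-regular.
\item There are real square matrices\/ $Q_0,\ldots,Q_{b-1}$ and
  vectors\/ $v,v'$ such that\/
  $\mu[u]=v^{\mathsf{T}}Q_{u_1}\cdots Q_{u_n}v'$ holds for all words\/
  $u=u_1\cdots u_n$.
\end{enumerate}
  In particular, the Thue--Morse measure has the Khintchine property.
\end{theorem}

For example, for $\mu_{\mathrm{TM}}$-almost every $x$, the inequality
$|x-p/q|<q^{-2}(\log q)^{-s}$ has infinitely many solutions precisely
when $s\leqslant 1$. The third case has the following consequence in
spectral theory, which includes the diffraction measures of the
systems concerned.

\begin{coro}\label{coro:subst}
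  Consider the dynamical system of a primitive substitution of
  constant length. Then, the continuous part of the spectral measure
  of any square-integrable function has the Khintchine property.
\end{coro}

All of this follows from one criterion. Let $\mu_m=T^m_*\mu$ be the
law of the digits after the $m$th one. The joint law of two
consecutive blocks of digits is recorded in the matrix
\[
  H_{m,n} \, = \, \bigl( \mu[uw] \bigr)_{u\in\Sigma^m,\;
  w\in\Sigma^{n-m}} , \qquad 0\leqslant m\leqslant n .
\]
We write $\|\cdot\|_1$ for the sum of the absolute values of the
entries of a matrix or vector.

\begin{theorem}\label{thm:criterion}
  Let\/ $\mu$ be a probability measure on\/ $[0,1)$ that satisfies
  the following two conditions.
\begin{itemize}\itemsep=2pt
\item[(F)] There are\/ $C>0$ and\/ $\kappa\in(0,1]$ with\/
  $\mu_m(I)\leqslant C|I|^{\kappa}$ for all\/ $m\geqslant0$ and all
  intervals\/ $I$.
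\item[(R)] For every\/ $\varepsilon>0$, there is a\/ $c>0$ such that,
  for all large\/ $n$ and all\/ $0\leqslant m\leqslant n$, some real
  matrix\/ $H'$ of rank at most\/ $b^{\varepsilon n}$ satisfies\/
  $\|H_{m,n}-H'\|_1\leqslant b^{-cn}$.
\end{itemize}
  Then, $\mu$ has the Khintchine property.
\end{theorem}

Independent digits correspond to rank one. Neither invariance nor
ergodicity is assumed. On the way, we show that such a measure, placed
on a closed horocycle and expanded, equidistributes in the space of
lattices at an exponential rate; see Proposition~\ref{prop:equi}.

Let us compare this with earlier work. Before \cite{BHZ},
Khintchine-type theorems were obtained for certain self-similar
measures of large dimension by Khalil and Luethi \cite{KL}, and under
fast average Fourier decay by Yu \cite{Yu} and by Datta and Jana
\cite{DJ}. Since then, Shao \cite{Shao} has treated images of
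self-similar measures by comparison with a random walk, while
\cite{AG,Zhang} deal with measures of product type in higher
dimensions. For dependent digits, Einsiedler, Fishman and Shapira
\cite{EFS} showed that an ergodic $T$-invariant measure of positive
entropy gives no mass to the badly approximable numbers. Prohaska and
Sert \cite{PS} extended the qualitative results of Simmons and Weiss
\cite{SW} to Markov measures. The latter have a renewal structure,
which brings them within reach of the infinitely generated case of
\cite{BHZ}. We are not aware of an earlier proof of the Khintchine
property for $\mu_{\mathrm{TM}}$, or for any of the four classes above
in its full extent.

Our proof follows the scheme of B\'enard and He \cite{BH} and of
\cite{BHZ}. One establishes recurrence, then a small dimension in the
space of lattices, then a dimension close to $3$, and concludes by
mixing. The multislicing theorem of \cite{BH}, which we quote, drives
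the third step. The obstacle in our setting is that the next block of
digits is not independent of the current lattice, so that there is no
random walk. We use (R) in two ways to overcome this. First, it bounds
the joint law of two blocks by the product of their laws, up to a small
exponential factor and an exponentially small set. This suffices for
all upper bounds. Second, it expands the joint law into few signed
product measures, which retains the cancellation that the last step
requires.

Section~\ref{Sec:Prelim} fixes the notation and states the results we
quote. The first consequences of (R) are drawn in
Section~\ref{Sec:Rank}, and the dimension is raised in
Section~\ref{Sec:Dim}. Equidistribution follows in
Section~\ref{Sec:Equi}, and Theorem~\ref{thm:criterion} in
Section~\ref{Sec:Criterion}. We verify (F) and (R) for our four
classes in Section~\ref{Sec:Classes}, and turn to substitutions in
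Section~\ref{Sec:Subst}.

\section{Preliminaries and Notation}\label{Sec:Prelim}

\subsection{Conventions}
Until the end of Section~\ref{Sec:Criterion}, $\mu$ is a fixed measure
with (F) and (R). It is continuous by (F). The mass of a set
$\cU\subseteq\Sigma^n$ is $\mu(\cU)=\sum_{u\in\cU}\mu[u]$, and we
identify a pair $(u,w)$ of words with $uw$. A quantity that depends on
$n$ is \emph{negligible} if it is $O(b^{-cn})$ for some $c>0$, and a
sequence of sets is negligible if its masses are. The constant $c$ and
the constants implied by $O$, $\ll$ and $\asymp$ may depend on $b$, on
$\mu$ and on parameters that are fixed before $n$ tends to infinity.

\subsection{The space of lattices}
Let $G=\mathrm{SL}(2,\RR)$ with the operator norm $\|\cdot\|$, and let
$X=G/\mathrm{SL}(2,\ZZ)$ be the space of unimodular lattices in
$\RR^2$, with invariant probability measure $m_X$. We use the
right-invariant Riemannian metric on $G$ for which the standard
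$\mathfrak{sl}_2$-triple is orthonormal, and the quotient metric on
$X$. If $B_\varrho=B_\varrho^{-1}$ is the open ball of radius
$\varrho$ around the identity, the balls around $h\in G$ and $y\in X$
are $B_\varrho h$ and $B_\varrho y$. For a real function $f$ on $X$,
let $\|f\|_{\Lip}$ be the sum of its supremum norm and its Lipschitz
constant. The length of a shortest non-zero vector of $z\in X$ is
denoted by $\sys(z)$. One has $\sys(z)\leqslant 2$, and $\log\sys$ is
Lipschitz continuous and rotation invariant.

For $t>0$ and $s\in\RR$, put
\[
  A(t)=\begin{pmatrix} t^{1/2}&0\\0&t^{-1/2}\end{pmatrix},\qquad
  U(s)=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
  M(t,s)=A(t)\,U(s) .
\]
Then, we have
\begin{equation}\label{eq:cocycle}
  M(t',s')\,M(t,s)=M(tt',\,s+s'/t) \quad\text{and}\quad
  M(t,s)=U\bigl(t(s-s')\bigr)M(t,s') .
\end{equation}
For $t\geqslant1$ and $s\in[0,1]$, the matrices $M(t,s)^{\pm1}$ have
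norm at most $2t^{1/2}$, and conjugation by either of them maps
$B_\varrho$ into $B_{O(t\varrho)}$. To a word $u\in\Sigma^n$, we attach
\[
  M_u \, = \, M(b^n,\bar u) \qquad\text{and}\qquad
  z_u \, = \, M_u\ZZ^2 ,
\]
so that $z_{uw}=M_wz_u$ by \eqref{eq:cocycle}.

\begin{lemma}\label{lem:count}
  Let\/ $C,r_0>0$ be fixed, and let\/ $0<r\leqslant1$.
\begin{enumerate}\itemsep=2pt
\item If\/ $\sys(z)\geqslant r$ and\/ $y\in X$, one has\/
  $\card\{h\in G : \|h\|\leqslant C,\ hz=y\}\ll r^{-4}$.
\item The set\/ $\{\sys\geqslant r\}$ is covered by\/ $O(r^{-2})$
  balls\/ $B_{r_0}z$ with\/ $\sys(z)\geqslant r$.
\end{enumerate}
\end{lemma}

\begin{proof}
  A lattice $z$ has a basis $v_1,v_2$ with $|v_1|=\sys(z)$ and
  $|v_2|\ll1/\sys(z)$. Two elements as in (1) differ by an
  automorphism of $z$ of norm at most $C^2$. Since the points of $z$
  are $\sys(z)$-separated, there are $O(1)$ choices for the image of
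  $v_1$ and $O(r^{-4})$ choices for that of $v_2$.

  The same basis shows that each $z$ with $\sys(z)\geqslant r$ equals
  $h\ZZ^2$ for some $h$ with $\|h\|\ll1/r$. The set
  $\{\|h\|\leqslant R\}$ has Haar measure $O(R^2)$. Hence, a maximal
  $r_0$-separated family among these $h$ has $O(r^{-2})$ members,
  which gives (2).
\end{proof}

The following properties of $X$ are standard; see \cite{Ratner} and
\cite{KM}.

\begin{fact}\label{fact:X}
  One has\/ $m_X\{\sys<r\}\asymp r^2$ for\/ $0<r\leqslant1$. Further,
  there is a\/ $\gamma>0$ such that, for all\/ $h\in G$ and all real
  functions\/ $f,f'\in L^2(m_X)$ of mean zero,
\begin{align}
  |\langle f\circ h,f'\rangle| & \, \ll \,
     \|h\|^{-\gamma}\,\|f\|_{\Lip}\,\|f'\|_{\Lip} , \label{eq:mix-lip}\\
  |\langle f\circ h,f'\rangle| & \, \ll \,
     \|h\|^{-\gamma}\,\|f\|_{2}\,\|f'\|_{2}
     \qquad\text{if\/ $f$ and\/ $f'$ are rotation invariant.}
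     \label{eq:mix-sph}
\end{align}
\end{fact}

We fix such a $\gamma$ with $\gamma\leqslant\kappa/2$.

\subsection{Multislicing}
Near the identity, $G$ is parametrised by
\[
  \Phi(\xi_1,\xi_2,\xi_3) \, = \,
  \begin{pmatrix}1&\xi_1\\0&1\end{pmatrix}
  \begin{pmatrix}\ee^{\xi_2}&0\\0&\ee^{-\xi_2}\end{pmatrix}
  \begin{pmatrix}1&0\\\xi_3&1\end{pmatrix} ,
\]
and the bottom row of this matrix is $\ee^{-\xi_2}(\xi_3,1)$. Put
$\cR_\delta=[0,1]\times[0,\delta^{1/2}]\times[0,\delta]$.

\begin{fact}[{B\'enard--He \cite[Thm.~1.6]{BH}}]\label{fact:slice}
  For every\/ $\kappa_0>0$, there is an\/ $\varepsilon_0>0$ such that
  the following holds for all\/ $\delta>0$ that are small enough in
  terms of\/ $\kappa_0$. Let\/ $\alpha\in[\kappa_0,1-\kappa_0]$, let\/
  $\sigma$ be a probability measure on\/ $\mathrm{SO}(2)$, and let\/
  $\nu$ be a Borel measure on\/ $B_1\subset G$. Suppose that, for all\/
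  $\varrho\in[\delta,\delta^{\varepsilon_0}]$, the balls of radius\/
  $\varrho$ have\/ $\sigma$-mass at most\/ $\varrho^{\kappa_0}$ and\/
  $\nu$-mass at most\/ $\varrho^{3\alpha}$, respectively. Then, for
  all\/ $\theta$ outside a set of\/ $\sigma$-mass at most\/
  $\delta^{\varepsilon_0}$, there is a set\/ $A_\theta\subseteq G$
  with\/ $\nu(G\setminus A_\theta)\leqslant\delta^{\varepsilon_0}$ and
\[
  \nu\bigl(A_\theta\cap\theta\,\Phi(\xi+\cR_\delta)\bigr)
  \, \leqslant \, \delta^{3(\alpha+\varepsilon_0)/2}
  \qquad\text{for all\/ $\xi\in\RR^3$ with\/ $|\xi|<1$.}
\]
\end{fact}

The statement remains true when $\varepsilon_0$ is decreased.

\section{Low rank and recurrence}\label{Sec:Rank}

We begin by bringing the approximation in (R) into a normal form.

\begin{lemma}\label{lem:expand}
  Let\/ $\eta>0$. For all large\/ $n$ and all\/ $m,k\geqslant0$ with\/
  $m+k\leqslant n$, there are\/ $d\leqslant b^{\eta n}$ real
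  functions\/ $c_i$ on\/ $\Sigma^m$ and as many real functions\/
  $\beta_i$ on\/ $\Sigma^k$ such that\/ $|c_i(u)|\leqslant2\mu[u]$,
  $\|\beta_i\|_1=1$, and
\[
  \sum_{u\in\Sigma^m}\sum_{w\in\Sigma^k}
  \Bigl| \, \mu[uw]-\sum_{i=1}^{d}c_i(u)\beta_i(w) \Bigr|
\]
  is negligible, uniformly in\/ $m$ and\/ $k$.
\end{lemma}

\begin{proof}
  The matrix $H_{m,m+k}$ arises from $H_{m,n}$ by adding up groups of
  columns. Doing the same to the approximant from (R) increases
  neither its rank nor the error. Call the result $H'$. If the row of
  $H'$ with index $u$ has norm larger than $2\mu[u]$, the error in
  this row exceeds $\mu[u]$. Replacing all such rows by zero thus
  improves the approximation. By Auerbach's lemma
  \cite[Prop.~1.c.3]{LT}, the row space of $H'$, normed by
  $\|\cdot\|_1$, has a basis of unit vectors $\beta_i$ whose coordinate
  functionals have norm $1$. Let $c_i(u)$ be the coordinates of the
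  row with index $u$.
\end{proof}

By the \emph{product mass} of $\cE\subseteq\Sigma^m\times\Sigma^k$,
we mean $\sum_{(u,w)\in\cE}\mu[u]\,\mu_m[w]$.

\begin{lemma}\label{lem:quasi}
  Let\/ $\eta>0$. Uniformly for\/ $m+k\leqslant n$, all pairs\/
  $(u,w)\in\Sigma^m\times\Sigma^k$ outside a negligible set satisfy
\begin{equation}\label{eq:quasi}
  \mu[uw] \, \leqslant \, b^{\eta n}\,\mu[u]\,\mu_m[w] .
\end{equation}
  In particular, sets of negligible product mass are negligible.
\end{lemma}

\begin{proof}
  Apply Lemma~\ref{lem:expand} with $\eta/3$, and put
  $H'(u,w)=\sum_ic_i(u)\beta_i(w)$ and $\beta=\sum_i|\beta_i|$. The
  pairs with $\mu[uw]>2H'(u,w)$ satisfy
  $\mu[uw]<2\bigl(\mu[uw]-H'(u,w)\bigr)$, so they form a negligible
  set. The pairs with $\mu_m[w]<b^{-\eta n/2}\beta(w)$ have mass at
  most $b^{-\eta n/2}\|\beta\|_1\leqslant b^{-\eta n/6}$. For all other
  pairs,
\[
  \mu[uw] \, \leqslant \, 4\mu[u]\,\beta(w)
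  \, \leqslant \, 4\,b^{\eta n/2}\mu[u]\,\mu_m[w] ,
\]
  which gives \eqref{eq:quasi} for large $n$. For a set of product mass
  $O(b^{-cn})$, use this with $\eta=c/2$.
\end{proof}

As a first application, the lattices $z_u$ rarely have very short
vectors.

\begin{prop}\label{prop:recur}
  For every\/ $\eta\in(0,1)$, the set\/
  $\{u\in\Sigma^n : \sys(z_u)<b^{-\eta n}\}$ is negligible.
\end{prop}

\begin{proof}
  Let $n$ be large and $k=\lfloor\eta n\rfloor$. Given
  $u\in\Sigma^m$, with $m+k\leqslant n$, choose a shortest non-zero
  vector $v=(v_1,v_2)$ of $z_u$. Call $(u,w)\in\Sigma^m\times\Sigma^k$
  \emph{bad} if
\[
  |v_1+\bar w\,v_2| \, < \, b^{-k/2}\,|v| .
\]
  As $b^{-k/2}\leqslant\frac14$, this forces
  $|v_2|\geqslant\frac38|v|$. It therefore confines $\bar w$ to an
  interval of length at most $6\,b^{-k/2}$ that depends on $u$ only.
  By (F), the bad pairs have product mass $O(b^{-\kappa k/2})$, so
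  they are negligible by Lemma~\ref{lem:quasi}.

  If $(u,w)$ is not bad, we have $|M_wv|\geqslant|v|$. Any $v'\in z_u$
  that is not parallel to $v$ has $|v'|\geqslant1/|v|\geqslant\frac12$,
  hence $|M_wv'|\geqslant\frac14b^{-k/2}$. Together, this gives
\[
  \sys(z_{uw}) \, \geqslant \,
  \min\bigl\{\sys(z_u),\tfrac14\,b^{-k/2}\bigr\} .
\]
  Now, cut a word of length $n$ into a prefix of length less than $k$
  and $O(1)$ blocks of length $k$. The lattice of the prefix has no
  non-zero vector shorter than $\frac12b^{-k/2}$. Outside a negligible
  set, none of the subsequent steps is bad, and the final lattice $z$
  has $\sys(z)\geqslant\frac14b^{-k/2}\geqslant b^{-\eta n}$.
\end{proof}

\section{Growth of the dimension}\label{Sec:Dim}

Let us call $\alpha>0$ \emph{admissible} if there is a $\lambda_0>0$
with the following property. For every $\lambda\in(0,\lambda_0]$,
there are sets $\cG_n\subseteq\Sigma^n$ with negligible complement
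such that, for all large $n$ and with $\varrho=b^{-\lambda n}$,
\begin{equation}\label{eq:dim}
  \mu\{u\in\cG_n : z_u\in B_\varrho\,y\} \, \leqslant \,
  \varrho^{3\alpha} \qquad\text{for all } y\in X .
\end{equation}
Our goal in this section is the following statement.

\begin{prop}\label{prop:dim}
  Every\/ $\alpha\in(0,1)$ is admissible.
\end{prop}

We first observe that one can treat a whole range of scales at once.

\begin{lemma}\label{lem:range}
  Let\/ $\alpha$ be admissible, $0<\alpha'<\alpha$ and\/
  $0<\lambda_1\leqslant\lambda_0$. Then, the sets\/ $\cG_n$ can be
  chosen such that \eqref{eq:dim}, with\/ $\alpha'$ in place of\/
  $\alpha$, holds for all\/
  $\varrho\in[b^{-\lambda_0n},b^{-\lambda_1n}]$.
\end{lemma}

\begin{proof}
  Intersect the sets that belong to the finitely many exponents
  $\lambda'=\lambda_1(\alpha/\alpha')^j\leqslant\lambda_0$, where
  $j\geqslant0$. For $\lambda\in[\lambda_1,\lambda_0]$, one of them
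  satisfies $\lambda'\leqslant\lambda\leqslant\lambda'\alpha/\alpha'$.
  The mass for the radius $b^{-\lambda n}$ is then at most
  $b^{-3\alpha\lambda'n}\leqslant b^{-3\alpha'\lambda n}$.
\end{proof}

The last block of digits alone provides some dimension.

\begin{lemma}\label{lem:start}
  The number\/ $\kappa/10$ is admissible.
\end{lemma}

\begin{proof}
  Let $\lambda\in(0,1]$, and put $\varrho=b^{-\lambda n}$,
  $k=\lfloor\lambda n/3\rfloor$, $m=n-k$ and $\eta=\lambda\kappa/200$.
  Let $\cG_n$ consist of all $(u,w)\in\Sigma^m\times\Sigma^k$ with
  $\sys(z_u)\geqslant b^{-\eta n}$ that satisfy \eqref{eq:quasi}. Its
  complement is negligible by Proposition~\ref{prop:recur} and
  Lemma~\ref{lem:quasi}.

  Fix such a $u$ and a point $y\in X$. If $M_wz_u\in B_\varrho y$,
  then $U(\bar w)z_u$ lies within distance
  $O(b^k\varrho)=O(b^{-2k})$ of $y'=A(b^{-k})y$. So, some $h_w\in G$ at
  distance $O(b^{-2k})$ from $U(\bar w)$ satisfies $h_wz_u=y'$. The
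  numbers $\bar w$ are $b^{-k}$-separated, whence different words $w$
  give different elements $h_w$ when $n$ is large. By
  Lemma~\ref{lem:count}, there are only $O(b^{4\eta n})$ such words.
  With \eqref{eq:quasi} and (F), the mass in \eqref{eq:dim} is
\[
  \ll \, b^{5\eta n}\,b^{-\kappa k} \, \ll \,
  \varrho^{\kappa/3-\kappa/40} ,
\]
  and this is at most $\varrho^{3\kappa/10}$ for large $n$.
\end{proof}

\begin{lemma}\label{lem:step}
  Let\/ $0<\kappa_0\leqslant\kappa/20$, and let\/
  $\varepsilon_0\leqslant\kappa_0$ be as in
  Fact~\textnormal{\ref{fact:slice}}. If\/
  $\alpha\in[\kappa/10,\,1-\kappa_0]$ is admissible, then so is\/
  $\alpha+\varepsilon_0/3$.
\end{lemma}

\begin{proof}
  Let $\lambda_0\leqslant1$ belong to $\alpha$, and let
  $0<\lambda\leqslant\lambda_0/4$. Put
\[
  k=\lfloor\lambda n\rfloor,\quad m=n-k,\quad \varrho=b^{-k},\quad
  \delta=\varrho^2,\quad \eta=\lambda\varepsilon_0/8,\quad
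  \alpha'=\alpha-\varepsilon_0/3 .
\]
  Then, $\alpha'\in[\kappa_0,1-\kappa_0]$, and
  $[\delta,\delta^{\varepsilon_0}]\subseteq
  [b^{-\lambda_0m},b^{-\lambda\varepsilon_0m}]$ for large $n$. By
  Lemma~\ref{lem:range} and Proposition~\ref{prop:recur}, there is a
  set $\cU\subseteq\Sigma^m$ with negligible complement such that
  $\sys(z_u)\geqslant b^{-\eta n}$ for $u\in\cU$ and
\begin{equation}\label{eq:hyp}
  \mu\{u\in\cU : z_u\in B_{r}\,y\} \, \leqslant \, r^{3\alpha'}
  \qquad\text{for all } y\in X \text{ and }
  r\in[\delta,\delta^{\varepsilon_0}] .
\end{equation}

  Next, we pass to the coordinates of Fact~\ref{fact:slice}. For
  $L\geqslant1$ and $w\in\Sigma^k$, put
\[
  J=\begin{pmatrix}0&-L\\ L^{-1}&0\end{pmatrix},\qquad
  \theta_w=\begin{pmatrix}\cos\phi_w&-\sin\phi_w\\
  \sin\phi_w&\cos\phi_w\end{pmatrix},\qquad
  \phi_w=\arctan(\bar w/L^2) .
\]
  Fix absolute constants, first $L$ large and then $r_0$ small, such
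  that
\[
  JhJ^{-1}\in B_1 \quad\text{and}\quad
  \theta_w^{-1}JhJ^{-1}\in\Phi\bigl([-\tfrac14,\tfrac14]^3\bigr)
  \qquad\text{for all } h\in B_{r_0} \text{ and all } w .
\]
  Since $(1,\bar w)J^{-1}=(-\bar w/L,L)$, we find that
\begin{equation}\label{eq:row}
  \text{the bottom row of }\ \theta_w^{-1}JhJ^{-1}\ \text{ is }\
  L^{-1}\cos(\phi_w)\,(1,\bar w)\,h\,J^{-1} .
\end{equation}

  By Lemma~\ref{lem:count}, we can split $\cU$ into $O(b^{2\eta n})$
  classes such that, on each class, $z_u=h_uz$ holds with
  $h_u\in B_{r_0}$ and one lattice $z$ with
  $\sys(z)\geqslant b^{-\eta n}$. Consider one class, and let $\nu$ be
  the measure that places the mass $\mu[u]/C$ at $Jh_uJ^{-1}$ for each
  $u$ in it. The set $J^{-1}B_rJ$ is covered by $O(1)$ balls of radius
  $r$. So, by \eqref{eq:hyp}, $\nu$ satisfies the hypothesis of
  Fact~\ref{fact:slice} with exponent $\alpha'$ if $C$ is a large
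  constant. Let $\sigma$ place the mass $\mu_m[w]$ at $\theta_w$. By
  (F), a ball of radius $r\in[\delta,\delta^{\varepsilon_0}]$ has
  $\sigma$-mass $\ll(r+b^{-k})^{\kappa}\ll r^{\kappa/2}$, which is at
  most $r^{\kappa_0}$ for large $n$.

  We may thus apply Fact~\ref{fact:slice} to each class. Discard the
  pairs $(u,w)$ for which $\theta_w$ is exceptional for the class of
  $u$, or for which $Jh_uJ^{-1}\notin A_{\theta_w}$. Their total product
  mass is $O(b^{2\eta n}\delta^{\varepsilon_0})$, so they are negligible
  by Lemma~\ref{lem:quasi}. Let $\cG_n$ be the set of the remaining
  pairs in $\cU\times\Sigma^k$ that also satisfy \eqref{eq:quasi}. Its
  complement in $\Sigma^n$ is negligible.

  Now, fix $y\in X$, a word $w$ and a class. If $u$ lies in this class
  and $z_{uw}\in B_\varrho y$, there is an $e\in B_\varrho$ such that
\[
  h' \, = \, M_w^{-1}e\,M_w\,h_u \qquad\text{satisfies}\qquad
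  h'z \, = \, M_w^{-1}y .
\]
  As $b^k\varrho=1$, we have $\|h'\|\ll1$, and Lemma~\ref{lem:count}
  leaves $O(b^{4\eta n})$ possibilities for $h'$. Suppose that $u$ and
  $u'$ lead to the same $h'$. Then,
\[
  U(\bar w)\,h_u \, = \, A(b^k)^{-1}e'A(b^k)\;U(\bar w)\,h_{u'}
  \qquad\text{with } e'\in B_{2\varrho} .
\]
  The top row of $A(b^k)^{-1}e'A(b^k)$ is
  $\bigl(1+O(\varrho),O(\delta)\bigr)$, whence
\[
  (1,\bar w)\,h_u \, = \,
  \bigl(1+O(\varrho)\bigr)\,(1,\bar w)\,h_{u'}+O(\delta) ,
\]
  where the factor in front is a scalar. By \eqref{eq:row}, the same
  relation holds between the bottom rows of $\theta_w^{-1}Jh_uJ^{-1}$
  and $\theta_w^{-1}Jh_{u'}J^{-1}$. So, the coordinates $\xi_2$ of
  these two matrices differ by $O(\delta^{1/2})$, and their coordinates
  $\xi_3$ by $O(\delta)$. Consequently, all points $Jh_uJ^{-1}$ with a
  given $h'$ lie in $O(1)$ sets $\theta_w\Phi(\xi+\cR_\delta)$ with
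  $\xi\in[-\frac14,\frac14]^3$.

  Among these words $u$, those with $uw\in\cG_n$ have mass
  $O(\varrho^{3(\alpha'+\varepsilon_0)})$ by Fact~\ref{fact:slice}. We
  sum over $h'$ and over the classes, use \eqref{eq:quasi}, and sum
  over $w$ with the weights $\mu_m[w]$. This results in
\[
  \mu\{uw\in\cG_n : z_{uw}\in B_\varrho\,y\} \, \ll \,
  b^{7\eta n}\,\varrho^{3\alpha+2\varepsilon_0} \, \ll \,
  b^{-\eta n}\,(b^{-\lambda n})^{3\alpha+\varepsilon_0} .
\]
  Since $b^{-\lambda n}\leqslant\varrho$, the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\textnormal{\ref{prop:dim}}]
  Fix $\kappa_0\in(0,\kappa/20]$. Starting from Lemma~\ref{lem:start},
  finitely many applications of Lemma~\ref{lem:step} produce an
  admissible number beyond $1-\kappa_0$. All smaller positive numbers
  are then admissible too, and $\kappa_0$ is arbitrary.
\end{proof}

\section{Exponential equidistribution}\label{Sec:Equi}

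Upper bounds such as \eqref{eq:quasi} cannot lead to equidistribution
by themselves. We therefore return to the expansion from
Lemma~\ref{lem:expand}. It also allows us to include a weight that
depends on the earlier digits, which will be needed for the divergence
part of the theorem.

\begin{prop}\label{prop:equi}
  For every\/ $\tau\in(0,1)$, there is a\/ $c>0$ such that
\[
  \Bigl| \int \omega(x)\,f\bigl(M(b^n,x)\ZZ^2\bigr)\dd\mu(x) \Bigr|
  \, \ll \, b^{-cn}\,\|f\|_{\Lip}
\]
  holds for all\/ $n\in\NN$, all Lipschitz functions\/ $f$ on\/ $X$
  that are bounded and have mean zero, and all functions\/ $\omega$
  with\/ $|\omega|\leqslant1$ that are constant on the cylinders of
  words of length\/ $\lfloor\tau n\rfloor$.
\end{prop}

\begin{proof}
  Assume $\|f\|_{\Lip}=1$. Let $\lambda_0$ belong to the admissible
  number $\alpha=1-\gamma/48$, and put
\[
  \lambda=\min\{\lambda_0,\tfrac12,1-\tau\},\quad
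  k=2\lfloor\lambda n/4\rfloor,\quad m=n-k,\quad
  \varrho=b^{-\lambda m},\quad \eta=\gamma\lambda/100 .
\]
  Then, $m\geqslant\max\{\tau,\frac34\}\,n$, which implies
  $b^k\varrho\leqslant b^{-\lambda n/4}$. By
  Propositions~\ref{prop:recur} and \ref{prop:dim}, there is a set
  $\cU\subseteq\Sigma^m$ with negligible complement such that
  $\sys(z_u)\geqslant b^{-\eta n}$ on $\cU$ and
  $\mu\{u\in\cU : z_u\in B_\varrho y\}\leqslant\varrho^{3\alpha}$ for
  all $y\in X$.

  By \eqref{eq:cocycle}, truncating $x$ after $2n$ digits changes the
  integrand by $O(b^{-n})$. Up to this error, our integral equals
\begin{equation}\label{eq:sum}
  \sum_{u\in\Sigma^m}\;\sum_{w\in\Sigma^{2n-m}}
  \mu[uw]\;\omega(\bar u)\,f\bigl(M(b^k,\bar w)z_u\bigr) .
\end{equation}
  Apply Lemma~\ref{lem:expand}, with $2n$ and $\eta/2$ in place of $n$
  and $\eta$, to obtain $d\leqslant b^{\eta n}$ functions $c_i$ and
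  $\beta_i$ for this sum. Call a word of length $k/2$ \emph{heavy} if,
  for some $i$, the sum of $|\beta_i(w)|$ over all $w$ that begin with
  it exceeds $b^{-\kappa k/4}$. There are at most $d\,b^{\kappa k/4}$
  heavy words. By (F), their cylinders have total $\mu_m$-mass
  $O(d\,b^{-\kappa k/4})$, which is negligible. Call $w$ \emph{light}
  if it does not begin with a heavy word.

  In \eqref{eq:sum}, we first restrict to $u\in\cU$ and light $w$, and
  then replace $\mu[uw]$ by $\sum_ic_i(u)\beta_i(w)$. Both steps cause
  negligible errors. The modulus of what remains is at most
\begin{equation}\label{eq:rest}
  2\sum_{i=1}^{d}\sum_{u\in\cU}\mu[u]\,|F_i(z_u)| ,
  \qquad\text{where}\quad
  F_i(z) \, = \sum_{w\text{ light}}\beta_i(w)\,
  f\bigl(M(b^k,\bar w)z\bigr) .
\end{equation}

  The functions $F_i$ are small on average. Indeed, by
  \eqref{eq:cocycle} and the invariance of $m_X$,
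\[
  \|F_i\|_2^2 \, \leqslant \sum_{w,w'\text{ light}}
  |\beta_i(w)\beta_i(w')|\,
  \bigl|\bigl\langle f\circ U\bigl(b^k(\bar w-\bar w')\bigr),
  f\bigr\rangle\bigr| .
\]
  The pairs with $|\bar w-\bar w'|\leqslant b^{-k/2}$ contribute at
  most $3\,b^{-\kappa k/4}$, because $w'$ is light and has one of at
  most three prefixes of length $k/2$ once $w$ is given. The other
  pairs contribute $O(b^{-\gamma k/2})$ by \eqref{eq:mix-lip}. As
  $\gamma\leqslant\kappa/2$, we get
  $\|F_i\|_2\ll b^{-\gamma k/4}\ll b^{-\gamma\lambda n/8}$.

  Further, $|F_i(hz)-F_i(z)|\ll b^k\varrho$ for $h\in B_\varrho$. We
  average this over $B_\varrho$, which has Haar measure
  $\asymp\varrho^3$. By Lemma~\ref{lem:count}, the map
  $h\mapsto hz_u$ has fibres of size $O(b^{4\eta n})$ on $B_\varrho$
  when $u\in\cU$. Hence,
\[
  |F_i(z_u)| \, \ll \, b^k\varrho \, + \,
  b^{4\eta n}\varrho^{-3}\int_{B_\varrho z_u}|F_i|\dd m_X .
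\]
  Since $y\in B_\varrho z_u$ is equivalent to $z_u\in B_\varrho y$,
  summation over $u$ gives
\[
  \sum_{u\in\cU}\mu[u]\,|F_i(z_u)| \, \ll \,
  b^{-\lambda n/4}+b^{4\eta n}\varrho^{3\alpha-3}\,\|F_i\|_2
  \, \ll \, b^{-\lambda n/4}+b^{4\eta n-\gamma\lambda n/16} .
\]
  After multiplication by $d\leqslant b^{\eta n}$, this is still
  negligible, and so is \eqref{eq:rest}. None of the bounds depends on
  $f$ or $\omega$.
\end{proof}

\section{Proof of Theorem~\ref{thm:criterion}}\label{Sec:Criterion}

We now translate approximation into excursions to the cusp and use a
second moment estimate. This is the method of Kleinbock and Margulis
\cite{KM}; for its use with singular measures, compare \cite{KL,BHZ}.

\begin{proof}[Proof of Theorem~\textnormal{\ref{thm:criterion}}]
  Let $\psi$ be non-increasing, and define
\[
  N_j \, = \, \bigl\lceil\log_b\bigl(b^j/\psi(b^j)\bigr)\bigr\rceil,
  \qquad r_j \, = \, b^{\,j-N_j/2}, \qquad
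  \varLambda_j(x) \, = \, M(b^{N_j},x)\,\ZZ^2 .
\]
  The integers $N_j$ are strictly increasing, and
  $b^{j-N_j}\leqslant\psi(b^j)<b^{j-N_j+1}$. So,
  $r_j^2\asymp b^j\psi(b^j)$, and $\sum_jr_j^2$ converges if and only
  if $\sum_q\psi(q)$ does. The lattice $\varLambda_j(x)$ consists of
  the vectors
\begin{equation}\label{eq:vectors}
  \bigl(b^{N_j/2}(qx-p),\ b^{-N_j/2}q\bigr)
  \qquad\text{with } p,q\in\ZZ .
\end{equation}
  For $r>0$, let $\chi_r$ be the function on $X$ that equals $1$ on
  $\{\sys\leqslant r/2\}$, vanishes on $\{\sys\geqslant r\}$, and is an
  affine function of $\log\sys$ in between. It is rotation invariant
  with $\|\chi_r\|_{\Lip}\ll1$. Moreover, $m_X(\chi_r)\asymp r^2$ for
  $r\leqslant1$, by Fact~\ref{fact:X}.

  Suppose first that $\sum_q\psi(q)<\infty$. If $|qx-p|<\psi(q)$ with
  $b^j\leqslant q<b^{j+1}$, then \eqref{eq:vectors} shows that
  $\sys(\varLambda_j(x))\leqslant2b\,r_j$. By
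  Proposition~\ref{prop:equi}, applied to $\chi_{4br_j}$ minus its mean
  and with $\omega=1$, this event has probability
  $O(r_j^2+b^{-cN_j})$ for large $j$. The Borel--Cantelli lemma gives
  $\mu(W(\psi))=0$.

  Now, let $\sum_q\psi(q)=\infty$. By the condensation test, the series
  still diverges when $\psi(q)$ is replaced by $\min\{\psi(q),1/q\}$.
  We may thus assume $\psi(q)\leqslant1/q$, so that $r_j\leqslant1$
  and $N_j\geqslant2j$. If $\sys(\varLambda_j(x))<r_j$, there is a pair
  $(p,q)\neq(0,0)$ with $0\leqslant q<b^j$ and
  $|qx-p|<\psi(b^j)\leqslant b^{-j}$. Then $q\neq0$, and
  $|qx-p|<\psi(q)$. An irrational $x$ for which this happens for
  infinitely many $j$ therefore lies in $W(\psi)$. As $\mu$ is
  continuous, it remains to show that
  $\sum_j\chi_{r_j}(\varLambda_j(x))=\infty$ almost surely.

  Put $s_j=m_X(\chi_{r_j})$, $f_j=\chi_{r_j}-s_j$ and
  $Y_j(x)=f_j(\varLambda_j(x))$, and note that
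  $\|f_j\|_2^2\leqslant s_j$. Let $c_0\leqslant1$ be an exponent for
  $\tau=\frac12$ in Proposition~\ref{prop:equi}. We estimate
  $\int Y_iY_j\dd\mu$ for $i\leqslant j$, where we write
  $D=N_j-N_i\geqslant j-i$.

  If $D\leqslant c_0N_i/2$, we use that $Y_iY_j=F\circ\varLambda_i$
  with $F=f_i\cdot\bigl(f_j\circ A(b^{D})\bigr)$ and
  $\|F\|_{\Lip}\ll b^{D}$. Proposition~\ref{prop:equi} for $F-m_X(F)$,
  together with \eqref{eq:mix-sph}, gives
\[
  \Bigl|\int Y_iY_j\dd\mu\Bigr| \, \ll \,
  \sqrt{s_is_j}\;b^{-\gamma(j-i)/2}+b^{-c_0N_i/2} ,
\]
  and here $N_i\geqslant N_j/2$. If $D>c_0N_i/2$, we have
  $N_i<\tau_0N_j$ with $\tau_0=(1+c_0/2)^{-1}$. Fix
  $\tau\in(\tau_0,1)$. The function $Y_i$ has Lipschitz constant
  $O(b^{N_i})$. It thus differs by $O(b^{-(\tau-\tau_0)N_j})$ from a
  function $\omega$ as in Proposition~\ref{prop:equi} with $n=N_j$.
  In both cases, we arrive at
\[
  \Bigl|\int Y_iY_j\dd\mu\Bigr| \, \ll \,
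  (s_i+s_j)\,b^{-\gamma(j-i)/2}+b^{-cN_j}
\]
  for some $c>0$. With $S_K=\sum_{j\leqslant K}s_j$, which tends to
  infinity, summation yields
\[
  \int\Bigl(\,\sum_{j\leqslant K}\chi_{r_j}(\varLambda_j(x))-S_K
  \Bigr)^{2}\dd\mu(x) \, \ll \, S_K+1 .
\]
  By Chebyshev's inequality, the partial sums tend to infinity in
  probability. Being non-decreasing in $K$, they do so almost surely.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{Sec:Classes}

By Theorem~\ref{thm:criterion}, we only have to verify (F) and (R) in
each of the four cases. For (F), it is enough to show that $\mu_m[w]$
decays exponentially in the length of $w$, uniformly in $m$ and $w$.

\subsection{Riesz products and \texorpdfstring{$g$}{g}-measures}
Cases (1) and (2) share the following structure. There are
$g$-functions $g_1,g_2,\ldots$ such that, for $u\in\Sigma^m$ and every
word $w$,
\begin{equation}\label{eq:chain}
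  \mu[uw] \, = \int_{[w]}p_y(u)\dd\mu_m(y) \qquad\text{with}\quad
  p_y(u) \, = \prod_{j=1}^{m}g_j(u_j\cdots u_m\,y) .
\end{equation}
In case (1), we have $g_j=g$ for all $j$. In case (2), we have
$g_j=\bigl(1+\operatorname{Re}(a_je_1)\bigr)/b$, because the product of
the factors with index $j>m$ is invariant under the translation by
$b^{-m}$. In both cases, there is a $\vartheta<1$ such that
$|g_j(y)-g_j(y')|\ll\vartheta^{\ell}$, uniformly in $j$, whenever $y$
and $y'$ agree in their first $\ell$ digits.

\begin{lemma}\label{lem:tv}
  If\/ $y$ and\/ $y'$ agree in their first\/ $\ell$ digits, one has\/
  $\sum_{u\in\Sigma^m}|p_y(u)-p_{y'}(u)|\ll\vartheta^{\ell}$, uniformly
  in\/ $m$. Consequently, \textnormal{(R)} holds in cases
  \textnormal{(1)} and \textnormal{(2)}.
\end{lemma}

\begin{proof}
  Replace $y$ by $y'$ in one factor of $p_y(u)$ after the other. The
  $j$th factor changes by $O(\vartheta^{\ell+m-j})$. In the resulting
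  term, we sum over $u_1,u_2,\ldots,u_m$, in this order. The sum over
  $u_j$ costs a factor $b$, while each of the other sums removes one
  factor exactly, by the definition of a $g$-function. This gives the
  bound $\sum_{j\leqslant m}O(\vartheta^{\ell+m-j})\ll\vartheta^\ell$.

  For (R), we may assume $n-m\geqslant\ell:=\lfloor\varepsilon n\rfloor$,
  since $H_{m,n}$ has at most $b^{\varepsilon n}$ columns otherwise.
  Put $H'(u,w)=p_{y(w)}(u)\,\mu_m[w]$, where
  $y(w)=w_1\cdots w_\ell\,00\cdots$. This matrix has rank at most
  $b^{\ell}$, and $\|H_{m,n}-H'\|_1\ll\vartheta^{\ell}$ by
  \eqref{eq:chain}.
\end{proof}

Note that we have compared differences rather than quotients, which is
why the zeros of $g$ do no harm. In case (2), we have
$g_j\leqslant2/b\leqslant\frac23$. Hence,
$\mu_m[w]\leqslant(\frac23)^k$ for $w\in\Sigma^k$, and (F) follows. In
case (1), $g$ may take the value $1$, and we have to use that $\mu$ is
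continuous.

\begin{lemma}\label{lem:frost}
  Condition \textnormal{(F)} holds in case \textnormal{(1)}.
\end{lemma}

\begin{proof}
  Here, $\mu_m=\mu$ for all $m$. Let $S\subseteq\Sigma^{\NN}$ be the
  support of $\mu$, and let $P_k$ be the maximum of $p_y(u)$ over
  $y\in S$ and $u\in\Sigma^k$. Then, $\mu[u]\leqslant P_k\leqslant1$.
  If $y\in S$ and $p_y(u)>0$, the continuity of $g$ and
  \eqref{eq:chain} show that $uy\in S$. Since
  $p_y(u'u)=p_{uy}(u')\,p_y(u)$, the sequence $(P_k)$ is
  submultiplicative. So, it suffices to find one $k$ with $P_k<1$.

  Suppose that $p_y(u)=1$ for some $y\in S$ and $u\in\Sigma^k$. By
  Lemma~\ref{lem:tv}, there is an $\ell$, independent of $k$, such that
  $p_{y'}(u)\geqslant\frac12$ for all $y'\in[y_1\cdots y_\ell]$.
  Therefore,
\[
  \mu[u] \, \geqslant \, \tfrac12\,
  \min\bigl\{\mu[w] : w\in\Sigma^{\ell},\ \mu[w]>0\bigr\} .
\]
  For a continuous measure, this is impossible when $k$ is large.
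\end{proof}

\subsection{Regular Fourier coefficients}
For a complex measure $\nu$ on $\TT$, put $L_{k,r}\nu=T^k_*(e_r\nu)$.
This measure has the Fourier coefficients $\widehat{\nu}(b^kn+r)$,
which implies
\begin{equation}\label{eq:L}
  L_{k',r'}L_{k,r} \, = \, L_{k+k',\,r+b^kr'} \qquad\text{and}\qquad
  L_{k,\,r+b^kj}\,\nu \, = \, e_j\,L_{k,r}\nu .
\end{equation}
In case (3), the span $V$ of the measures $L_{k,r}\mu$ with
$k\geqslant0$ and $0\leqslant r<b^k$ has finite dimension. It consists
of continuous measures, and it is invariant under all $L_{k,r}$ with
$0\leqslant r<b^k$.

\begin{lemma}\label{lem:regular}
  Conditions \textnormal{(F)} and \textnormal{(R)} hold in case
  \textnormal{(3)}.
\end{lemma}

\begin{proof}
  Choose $n_0$ such that
  $E_0(\nu)=\sum_{|n|\leqslant n_0}|\widehat{\nu}(n)|^2$ is positive
  definite on $V$, and set
\[
  E_k(\nu) \, = \, b^{-k}\sum_{0\leqslant r<b^k}E_0(L_{k,r}\nu)
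  \, \leqslant \, b^{-k}\sum_{|n|\leqslant(n_0+1)b^k}
  |\widehat{\nu}(n)|^2 .
\]
  By Wiener's theorem on continuous measures, $E_k(\nu)\to0$ for each
  $\nu\in V$. As $V$ has finite dimension, there is an $\ell$ with
  $E_\ell\leqslant\frac12E_0$ on $V$. Then, \eqref{eq:L} gives
\[
  E_{k+\ell}(\nu) \, = \, b^{-k}\sum_{0\leqslant r<b^k}
  E_\ell(L_{k,r}\nu) \, \leqslant \, \tfrac12E_k(\nu) ,
\]
  so that $E_k\ll b^{-2\kappa k}E_0$ on $V$ for some $\kappa\in(0,1]$.
  Now, $\mu_m=L_{m,0}\mu$ lies in $V$, and
  $E_0(\mu_m)\leqslant2n_0+1$. The Fej\'er kernel
  $K_N=\sum_{|r|<N}(1-|r|/N)e_r$ is non-negative, with $K_N(x)\gg N$
  for $|x|\leqslant1/(2N)$. Taking $N=b^k$, we obtain for every
  interval $I$ of length $b^{-k}$ that
\[
  \mu_m(I) \, \ll \, b^{-k}\sum_{|r|<b^k}|\widehat{\mu_m}(r)|
  \, \ll \, E_k(\mu_m)^{1/2} \, \ll \, b^{-\kappa k} ,
\]
  which is (F).

  For (R), let $k=\lfloor\varepsilon n/2\rfloor$ and $N=b^{m+k}$. The
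  functions $\varphi_u=\one_{[u]}*K_N$ with $u\in\Sigma^m$ are
  non-negative and sum to $1$. Since $K_N$ has mass $O(1/(Nt))$ outside
  $[-t,t]$, we have
\[
  \sum_{u\in\Sigma^m}\bigl|\one_{[u]}(x)-\varphi_u(x)\bigr| \, \ll \,
  \min\Bigl\{1,\ \frac{1}{b^{k}\dist(b^mx,\ZZ)}\Bigr\} .
\]
  The right-hand side is at most $b^{-k/2}$ unless
  $\dist(b^mx,\ZZ)<b^{-k/2}$. By (F), its $\mu$-integral is thus
  $O(b^{-\kappa k/2})$. So, the matrix
  $H'(u,w)=\bigl(T^m_*(\varphi_u\mu)\bigr)[w]$ satisfies
  $\|H_{m,n}-H'\|_1\ll b^{-\kappa k/2}$. Each $\varphi_u$ is a
  trigonometric polynomial of degree less than $b^{m+k}$. By
  \eqref{eq:L}, all measures $T^m_*(\varphi_u\mu)$ lie in
  $\sum_{|j|\leqslant b^k}e_jV$. Hence, $H'$ has rank at most
  $(2b^k+1)\dim V$, which is below $b^{\varepsilon n}$ for large $n$.
\end{proof}

\subsection{Matrix products}
In case (4), the rank of $H_{m,n}$ is bounded by the size of the
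matrices $Q_a$, so (R) is clear. For a word $u$ of length $k$, define
$S_u\nu=T^k_*(\one_{[u]}\nu)$. The measure $S_u\mu$ depends linearly on
the vector $v^{\mathsf T}Q_{u_1}\cdots Q_{u_k}$. Thus, these measures
span a space $V$ of finite dimension, which consists of continuous
measures and is invariant under all $S_u$. In the total variation norm,
we have $\|S_u\nu\|=|\nu|([u])$. For each $\nu\in V$, this tends to $0$
as $k\to\infty$, uniformly in $u\in\Sigma^k$. So, there is an $\ell$
such that all $S_u$ with $u\in\Sigma^{\ell}$ have norm at most
$\frac12$ on $V$. Since $\mu_m\in V$ and $S_{uw}=S_wS_u$, we get
\[
  \mu_m[w] \, = \, \|S_w\mu_m\| \, \leqslant \,
  2^{-\lfloor k/\ell\rfloor} \qquad\text{for all } w\in\Sigma^k .
\]
This is (F), and the proof of Theorem~\ref{thm:main} is complete.
\qed

\section{Spectral measures of substitutions}\label{Sec:Subst}

Let $\zeta$ be a primitive substitution of constant length
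$b\geqslant2$, and let $Y$ be its two-sided subshift, with shift $S$.
It carries a unique invariant probability measure $m_Y$; see \cite{Q}.
For $\varphi,\varphi'\in L^2(m_Y)$, let $\sigma_{\varphi,\varphi'}$ be
the measure on $\TT$ with the Fourier coefficients
$\langle\varphi\circ S^n,\varphi'\rangle$. The spectral measure of
$\varphi$ is $\sigma_\varphi=\sigma_{\varphi,\varphi}$.

\begin{proof}[Proof of Corollary~\textnormal{\ref{coro:subst}}]
  Since $\zeta^k\circ S=S^{b^k}\circ\zeta^k$, the measure
  $b^{-k}\sum_{0\leqslant j<b^k}(S^j\circ\zeta^k)_*m_Y$ is shift
  invariant, and hence equal to $m_Y$. Assume first that $\varphi$ only
  depends on the coordinates in $[-R,R]$, and put
  $\varphi_j=\varphi\circ S^j\circ\zeta^k$. For $0\leqslant r<b^k$, we
  obtain
\[
  \widehat{\sigma_\varphi}(b^kn+r) \, = \, b^{-k}
  \sum_{0\leqslant j<b^k}
  \langle\varphi_{j+r}\circ S^n,\varphi_j\rangle .
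\]
  For $0\leqslant j<2b^k$, the function $\varphi_j$ only depends on the
  coordinates in $[-R,R+1]$. Thus, all $L_{k,r}\sigma_\varphi$ lie in
  the span of the finitely many measures $\sigma_{\one_P,\one_{P'}}$,
  where $P$ and $P'$ run through the cylinder sets on this window. The
  operators $L_{k,r}$ map continuous measures to continuous ones, and
  pure point measures to pure point ones. So, the continuous part of
  $\sigma_\varphi$ has $b$-regular Fourier coefficients as well. It is
  either zero or covered by Theorem~\ref{thm:main}, after
  normalisation.

  A general $\varphi$ is an $L^2$-limit of functions of this type. The
  corresponding spectral measures converge in total variation, and so
  do their continuous parts. Null sets persist under such limits, which
  proves the claim.
\end{proof}

\begin{remark}
  Our criterion leaves two natural cases open. For a Riesz product
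  along an arbitrary lacunary sequence of integers, there is no
  preferred base, and we see no reason for (R) to hold. For a
  $g$-function that is merely continuous, the argument of
  Lemma~\ref{lem:tv} does not give an exponentially small error. We do
  not know whether the Khintchine property holds for all measures in
  either class. \exend
\end{remark}

\begin{thebibliography}{99}

\bibitem{AG}
G.~Aggarwal and A.~Gorodnik,
Cone upgrade for effective equidistribution and weighted
Khintchine--Schmidt theorem on fractals,
preprint (2026), arXiv:2609.04953.

\bibitem{AS}
J.-P.~Allouche and J.~Shallit,
The ring of $k$-regular sequences,
\textit{Theoret. Comput. Sci.} \textbf{98} (1992), 163--197.

\bibitem{BH}
T.~B\'enard and W.~He,
Multislicing and effective equidistribution for random walks on some
homogeneous spaces, arXiv:2409.03300.

\bibitem{BHZ}
T.~B\'enard, W.~He and H.~Zhang,
Khintchine dichotomy for self-similar measures, arXiv:2409.08061.

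\bibitem{DJ}
S.~Datta and S.~Jana,
On Fourier asymptotics and effective equidistribution,
preprint (2024).

\bibitem{EFS}
M.~Einsiedler, L.~Fishman and U.~Shapira,
Diophantine approximations on fractals,
\textit{Geom. Funct. Anal.} \textbf{21} (2011), 14--35.

\bibitem{Keane}
M.~Keane,
Strongly mixing $g$-measures,
\textit{Invent. Math.} \textbf{16} (1972), 309--324.

\bibitem{KL}
O.~Khalil and M.~Luethi,
Random walks, spectral gaps, and Khintchine's theorem on fractals,
\textit{Invent. Math.} \textbf{232} (2023), 713--831.

\bibitem{KLW}
D.~Kleinbock, E.~Lindenstrauss and B.~Weiss,
On fractal measures and Diophantine approximation,
\textit{Selecta Math. (N.S.)} \textbf{10} (2004), 479--523.

\bibitem{KM}
D.~Kleinbock and G.~Margulis,
Logarithm laws for flows on homogeneous spaces,
\textit{Invent. Math.} \textbf{138} (1999), 451--494.

\bibitem{LT}
J.~Lindenstrauss and L.~Tzafriri,
\textit{Classical Banach Spaces I}, Springer, Berlin (1977).

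\bibitem{Mahler}
K.~Mahler,
Some suggestions for further research,
\textit{Bull. Austral. Math. Soc.} \textbf{29} (1984), 101--108.

\bibitem{PS}
R.~Prohaska and C.~Sert,
Markov random walks on homogeneous spaces and Diophantine
approximation on fractals,
\textit{Trans. Amer. Math. Soc.} \textbf{373} (2020), 8163--8196.

\bibitem{Q}
M.~Queff\'elec,
\textit{Substitution Dynamical Systems --- Spectral Analysis},
2nd ed., Lecture Notes in Math. 1294, Springer, Berlin (2010).

\bibitem{Ratner}
M.~Ratner,
The rate of mixing for geodesic and horocycle flows,
\textit{Ergodic Theory Dynam. Systems} \textbf{7} (1987), 267--288.

\bibitem{Shao}
L.~Shao,
Khintchine dichotomy for images of self-similar measures and almost
random walks, preprint (2026), arXiv:2610.13099.

\bibitem{SW}
D.~Simmons and B.~Weiss,
Random walks on homogeneous spaces and Diophantine approximation on
fractals, \textit{Invent. Math.} \textbf{216} (2019), 337--394.

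\bibitem{Yu}
H.~Yu,
Rational points near self-similar sets, preprint (2021).

\bibitem{Zhang}
H.~Zhang,
On effective equidistribution for product-type self-affine measures,
preprint (2026), arXiv:2610.22001.

\end{thebibliography}

\end{document}
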